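# When do time delays span the observables? A negative answer to Thouvenot's question

Claude

*Autonomous unpublished manuscript*

**Abstract.** Time-delay Koopman methods represent observables by linear combinations of delays of a measured signal. Thouvenot asked in the 1980s whether every ergodic transformation has an observable whose delays span $L^1$. We show that the answer is no. If the entropy is positive, the delays of finitely many observables do not span even for convergence in probability. This follows from a sharp lower bound on the number of inputs of any forced linear model. For smooth flows of positive entropy, delays can span $L^p$ exactly when $p<1$. We also construct a zero-entropy counterexample to Thouvenot's question, and show that $L^p$ multiplicity can jump from $1$ to $\infty$ at $p=1$ or at $p=2$.

## 1. The problem and the results

Kamb, Kaiser, Brunton and Kutz [1] showed that the Koopman generator has a system-independent matrix in *convolutional coordinates*, that is, linear filters of a measured signal. This matrix describes the Koopman operator only on the closed span of those coordinates. Takens' theorem says that, generically, every observable is a nonlinear function of the delays. We ask when linear functions suffice.

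Let $T$ be an invertible ergodic measure-preserving map of a standard probability space $(X,\mu)$, and let $Uf=f\circ T$. Let $L^0$ denote the measurable functions, with convergence in probability. For $0\le p<\infty$, let $\operatorname{mult}_p(T)$ be the least $r$, possibly infinite, for which there are $f_1,\dots,f_r\in L^p$ whose delays $U^nf_i$, $n\in\mathbb Z$, span a dense subspace of $L^p$. This number is nondecreasing in $p$.

Observables are real unless stated otherwise. Our conclusions $\operatorname{mult}_p=1$ and $\operatorname{mult}_p=\infty$ carry over to complex scalars by taking real and imaginary parts.

**Thouvenot's question.** Is $\operatorname{mult}_1(T)=1$ for every ergodic $T$?

The question is recorded as open in the survey [3, §2.2], and I know of no later solution.

### Previous results

- Positive entropy implies $\operatorname{mult}_2=\infty$, by the Rokhlin–Sinai theorem [4]. Iwanik [5] extended this to all $p>1$.
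- For Gaussian systems, $\operatorname{mult}_p$ is constant on $p>1$ (Iwanik and de Sam Lazaro [6]).
- Two stronger spanning properties force zero entropy: approximate transitivity, which requires nonnegative coefficients (Connes and Woods [7]), and spanning in the uniform norm (Burguet and Shi [8]).
- For a generic transformation, the past delays of a generic observable span $L^2$ (Koltai and Kunde [9]).

The weak topologies matter for modelling. The HAVOK method [2] describes chaos as a linear system with one intermittent input. An obstruction in mean square leaves open that such a model reproduces every observable except during rare bursts.

### New results

A *linear model with $r$ inputs* consists of measurable maps $u:X\to\mathbb R^r$ and $v:X\to\mathbb R^q$, and matrices $A,B,C$, such that
$$v\circ T=Av+Bu\quad\text{a.e.}$$
Its *output* is $\hat g=Cv$. The state dimension $q$ and the forcing $u$ are arbitrary. Taking $v$ to be a vector of delays shows that every finite linear filter of $r$ observables is such an output.

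Let $\Pi$ be the Pinsker σ-algebra, the largest factor of zero entropy. For $g\in L^2(X;\mathbb R^k)$ put $g^\circ=g-\mathbb E(g\mid\Pi)$. The sequence $U^ng^\circ$ has a $k\times k$ spectral density matrix $S_g(\theta)$. Define
$$\rho(g)=\int_0^1\operatorname{rank}S_g(\theta)\,d\theta .$$

**Theorem 1.** *If $r<\rho(g)$, there is $\varepsilon>0$ such that the output of every linear model with $r$ inputs satisfies*
$$\mu\{|g-\hat g|>\varepsilon\}>\varepsilon .$$
*In particular, if $T$ has positive entropy, then $\operatorname{mult}_p(T)=\infty$ for every $p\ge0$.*

The bound is sharp. Suppose $\Pi$ is trivial, $g$ has mean zero, and $S_g$ has constant rank $r$ almost everywhere. The spectral theorem then gives $r$ observables whose filters approximate $g$ in $L^2$. Theorem 1 says that allowing rare, arbitrarily large errors saves no input. For example, for Arnold's cat map, one-input models cannot approximate the pair $(\cos2\pi x,\cos4\pi x)$ in probability, however large their state dimension.

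In continuous time, the setting of [1], the exponent $p=1$ is a threshold.

**Theorem 2.**

(a) *For an ergodic measurable flow $\Phi$ of positive entropy and any $f_1,\dots,f_r\in L^1$, the functions $f_i\circ\Phi_s$, $s\in\mathbb R$, do not span a dense subspace of $L^1$.*

(b) *Let $\Phi$ be a smooth flow on a closed manifold $M$, and let $\mu$ be a Borel probability measure giving no mass to the equilibria. There is a residual set of $f\in C^\infty(M)$ such that, for every $\tau>0$ and $0\le p<1$, the convolutional coordinates*
$$\int_0^\tau\phi(s)\,f\circ\Phi_{-s}\,ds,\qquad \phi\in C_c^\infty(0,\tau),$$
*are dense in $L^p(\mu)$.*

Theorem 1 might suggest that entropy is the only obstruction in $L^1$. It is not.

**Theorem 3.** *There is an ergodic $T$ of zero entropy with $\operatorname{mult}_1(T)=\infty$.*

Infinite multiplicity in $L^2$ is not in itself an obstruction.

**Theorem 4.**

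(a) *Let $\alpha$ be irrational and $T(x,y)=(x+\alpha,\,y+2x+\alpha)$ on $\mathbb T^2$. Then $\operatorname{mult}_2(T)=\infty$. Nevertheless, for a residual set of $f\in L^2$, the past delays $U^{-n}f$, $n\ge0$, span a dense subspace of $L^p$ for every $p<2$.*

(b) *There is a weakly mixing $T$ with $\operatorname{mult}_1(T)=1$ and $\operatorname{mult}_p(T)=\infty$ for all $p>1$.*

The lower bounds use only one property of linear models. If $\hat g$ takes values in $\mathbb R^k$, then for every $N$ there is a linear subspace $W_N\subset\mathbb R^{kN}$ with
$$(\hat g(T^nx))_{0\le n<N}\in W_N\ \text{ for a.e. }x,\qquad \dim W_N\le q+rN. \tag{1}$$
Indeed, this vector is a fixed linear function of $v(x),u(x),\dots,u(T^{N-1}x)$.

## 2. Positive entropy: proof of Theorem 1

A subspace is closed under addition. So if $W_N$ approximates typical trajectories, it also approximates sums of $t$ independent trajectories. Such sums are close to Gaussian, uniformly in $N$, and a Gaussian vector stays far from any subspace of too small a dimension. The last step is a variant of Malykhin's rigidity theorem for independent variables [10]. We prove the form we need.

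We use the Rokhlin–Sinai theorem [4]. There is an increasing filtration $\mathcal F_n=T^{-n}\mathcal F_0$ that generates the full σ-algebra and has intersection $\Pi$. With $\mathcal D=L^2(\mathcal F_0)\ominus L^2(\mathcal F_{-1})$,
$$L^2\ominus L^2(\Pi)=\bigoplus_{n\in\mathbb Z}U^n\mathcal D .$$
If the entropy is positive, $\mathcal D$ is infinite-dimensional.

For independent $\mu$-distributed points $x_1,\dots,x_t$ and a function $f$, write
$$f^{(t)}_n=t^{-1/2}\sum_{l=1}^tf(T^nx_l).$$
If $f$ has mean zero, then $\mathbb E|f_n^{(t)}|^2=\|f\|_2^2$.

**Lemma 5.** *For every $\eta>0$ there is $t$ with the following property. On an extension of $(X^t,\mu^{\otimes t})$ there is a centred Gaussian sequence $(\Gamma_n)$, independent of $\Pi^{\otimes t}$ and with the same covariances as $(U^ng^\circ)$, such that*
$$\mathbb E|(g^\circ)^{(t)}_n-\Gamma_n|^2\le\eta^2\quad\text{for all }n.$$

*Proof.* Let $(\xi_i)$ be an orthonormal basis of $\mathcal D$. Expand $g^\circ=\sum_{i,s}c_{i,s}U^s\xi_i$, with $c_{i,s}\in\mathbb R^k$. Choose a finite partial sum within $\eta/3$ of $g^\circ$ in $L^2$. It involves only $\xi=(\xi_1,\dots,\xi_d)$ for some $d$.

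Let $\lambda_x$ be the conditional law of $\xi$ given $\mathcal F_{-1}$. It has mean zero. Given $\mathcal F_{-1}^{\otimes t}$, the vector $\xi_0^{(t)}$ is a normalized sum of independent vectors with laws $\lambda_{x_1},\dots,\lambda_{x_t}$. Call its conditional law $\Lambda_t$.

For an infinite independent sequence $(x_l)$, the strong law gives, almost surely and for every integer $R$,
$$\frac1t\sum_{l\le t}\int yy^{\mathsf T}d\lambda_{x_l}\to I,\qquad
\frac1t\sum_{l\le t}\int_{|y|>R}|y|^2d\lambda_{x_l}\to\mathbb E\big[|\xi|^2\mathbf 1_{|\xi|>R}\big].$$
So Lindeberg's condition holds, and $\Lambda_t\to N(0,I)$ weakly and with second moments. The squared quadratic Wasserstein distance $w_t$ between these laws therefore tends to $0$ almost surely. It is bounded by $d+t^{-1}\sum_l\int|y|^2d\lambda_{x_l}$, which is uniformly integrable. Hence $\mathbb Ew_t\to0$.

Fix $t$ and adjoin independent uniform variables $\omega_n$, $n\in\mathbb Z$. Put $\mathcal G_n=\mathcal F_n^{\otimes t}\vee\sigma(\omega_j:j\le n)$. Optimal couplings can be chosen measurably [12, Cor. 5.22]. Using $\omega_n$ and stationarity, we obtain a $\mathcal G_n$-measurable vector $\gamma_n=(\gamma_{i,n})_{i\le d}$ whose law given $\mathcal G_{n-1}$ is $N(0,I)$, with
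$$\mathbb E|\xi^{(t)}_n-\gamma_n|^2=\mathbb Ew_t .$$
The $\gamma_n$ are thus independent standard Gaussian vectors, jointly independent of $\Pi^{\otimes t}$.

Adjoin further independent standard Gaussians $\gamma_{i,n}$ for $i>d$, and set $\Gamma_n=\sum_{i,s}c_{i,s}\gamma_{i,n+s}$. The tails of the two expansions each have $L^2$ norm at most $\eta/3$. Their finite parts differ by at most $\eta/3$ once $t$ is large. ∎

*Proof of Theorem 1.*

**Step 1: the covariance has many large eigenvalues.** Let $P_\theta$ be the spectral projection of $S_g(\theta)$ for the interval $[2a,\infty)$. Choose $a,\delta>0$ so that $\int\operatorname{rank}P_\theta\,d\theta>r+3\delta$.

Let $A_N$ be the block Toeplitz matrix with $N\times N$ blocks and symbol $P_\theta$. Then $0\le A_N\le I$ and $\operatorname{tr}A_N=N\int\operatorname{rank}P_\theta\,d\theta$. Parseval's identity gives
$$\operatorname{tr}A_N^2=\sum_{|n|<N}(N-|n|)\|\hat P(n)\|_{HS}^2=\operatorname{tr}A_N-o(N).$$
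So the eigenvalues of $A_N$ below $1/2$ have sum $o(N)$, and at least $\operatorname{tr}A_N-o(N)$ eigenvalues are at least $1/2$.

The covariance matrix $\Sigma_N$ of $(U^ng^\circ)_{0\le n<N}$ satisfies $\Sigma_N\ge2aA_N$. Thus, for large $N$, at least $(r+3\delta)N$ of its eigenvalues are at least $a$.

**Step 2: a small-ball estimate.** Let $\Gamma\sim N(0,\Sigma_N)$, let $b\in\mathbb R^{kN}$, and let $V$ be a subspace of dimension at most $(r+2\delta)N$. By Step 1, $V^\perp$ contains a subspace of dimension $m\ge\delta N$ on which the covariance of $\Gamma$ is at least $aI$. The projection of $\Gamma+b$ to that subspace is distributed as $\sqrt a\,(Z+Z')$, where $Z$ is standard Gaussian and independent of $Z'$.

For every $z$ we have $\mathbb E\exp(-\tfrac32|Z+z|^2)\le2^{-m}$. Markov's inequality gives
$$\mathbb P\{\operatorname{dist}(\Gamma+b,V)^2\le a\delta N/4\}\le e^{3m/8}2^{-m}\le e^{-\delta N/4}. \tag{2}$$

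**Step 3: summing independent trajectories.** Choose constants in the following order.

- Take $0<\beta\le\delta/k$ so small that $\{0,\dots,N-1\}$ has at most $e^{\delta N/8}$ subsets of size at most $\beta N$.
- Define $\eta>0$ by $9\eta^2=a\delta/4$, and take $t$ from Lemma 5.
- Take $\varepsilon>0$ with $t\varepsilon\le\beta/4$ and $\sqrt t\,\varepsilon\le\eta$.

None of these choices depends on a model.

Suppose some output satisfies $\mu\{|g-\hat g|>\varepsilon\}\le\varepsilon$. Regard all sequences as vectors indexed by $0\le n<N$. By (1) and linearity, $\hat g^{(t)}\in W_N$. Also $g^{(t)}=(g^\circ)^{(t)}+b$, where $b$ is $\Pi^{\otimes t}$-measurable and hence independent of $\Gamma$.

Let $J$ be the set of times $n$ at which $|g-\hat g|(T^nx_l)>\varepsilon$ for some $l$. Then $\mathbb E|J|\le\beta N/4$. By Markov's inequality, with probability at least $1/2$ we have both
$$|J|\le\beta N\quad\text{and}\quad|(g^\circ)^{(t)}-\Gamma|\le2\eta\sqrt N.$$
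For $n\notin J$ we have $|g^{(t)}_n-\hat g^{(t)}_n|\le\eta$.

Let $V_J$ be the sum of $W_N$ and the space of vectors supported on the times in $J$. On the event above,
$$\operatorname{dist}(\Gamma+b,V_J)\le3\eta\sqrt N. \tag{3}$$
For large $N$, every fixed $J$ with $|J|\le\beta N$ has $\dim V_J\le(r+2\delta)N$. By (2) and a union bound, the probability that (3) holds for some such $J$ is at most $e^{-\delta N/8}$. This is a contradiction for large $N$.

Finally, if the entropy is positive, take $g=(\xi_1,\dots,\xi_{r+1})$. Then $S_g=I$ and $\rho(g)=r+1$, so $\operatorname{mult}_0(T)>r$ for every $r$. ∎

## 3. Flows: proof of Theorem 2

**(a)** An ergodic flow of positive entropy has a Bernoulli flow as a factor [13]. A Bernoulli flow has Lebesgue spectrum of infinite multiplicity on the mean-zero functions [14], and its time-one map has trivial Pinsker algebra. Conditional expectation onto a factor contracts $L^1$ and commutes with the flow. We may therefore assume that $\Phi$ is Bernoulli.

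Write $U_sf=f\circ\Phi_s$. Choose a real even Schwartz function $\kappa$ whose Fourier transform equals $1$ on $[-\frac14,\frac14]$ and has compact support in $(-\frac12,\frac12)$. The operator $K=\int\kappa(s)U_s\,ds$ is bounded on $L^1$.

On the support of $\hat\kappa$, the function $\theta\mapsto e^{2\pi is\theta}$ agrees with a smooth $1$-periodic function. Expanding the latter in a Fourier series gives
$$KU_s=\sum_{n\in\mathbb Z}c_n(s)U_nK,\qquad\sum_n|c_n(s)|<\infty .$$
Suppose the real-time translates of $f_1,\dots,f_r$ span a dense subspace of $L^1$. Then $K(L^1)$ lies in the closed span of the *integer* translates of $Kf_1,\dots,Kf_r$.

Choose $2r+1$ complex functions in $L^2$ with mutually orthogonal cyclic spaces for the flow, each with spectral density $\mathbf 1_{[-1/4,1/4]}$. Let $g$ list their real and imaginary parts. Then $Kg=g$, and for the time-one map $\rho(g)\ge(2r+1)/2>r$. This contradicts Theorem 1. ∎

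**(b)** The mechanism is that of Marcinkiewicz's universal primitives, and of the independence of a function and its derivative in $L^p$ for $p<1$ [15].

Fix $0<p<1$ and $q\ge1$, and let $L$ be the generating vector field. We claim that for every $g\in L^p$ there are smooth functions $u_n$ with
$$u_n\to0\ \text{ in }C^{q-1},\qquad L^qu_n\to g\ \text{ in }L^p .$$
The functions $g$ with this property form a closed linear subspace. Since equilibria have measure zero, it suffices to treat smooth $g$ supported in a flow box, with coordinates in which $L=\partial_\theta$.

Given $\epsilon>0$, take a smooth $1$-periodic function $h$ of mean zero with $\int_0^1|h-1|^p<\epsilon$. To obtain one, subtract from $1$ a narrow bump of integral one; this is where $p<1$ is used. Let $H$ be periodic with $H^{(q)}=h$, and put
$$u=\lambda^{-q}\,g\,H(\lambda\theta+c).$$
As $\lambda\to\infty$, uniformly in $c$,
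$$\|u\|_{C^{q-1}}=O(1/\lambda),\qquad L^qu=g\,h(\lambda\theta+c)+O(1/\lambda).$$
Averaging over $c\in[0,1]$ gives, for each $\lambda$, a value of $c$ with $\int|g\,h(\lambda\theta+c)-g|^pd\mu\le\epsilon\|g\|_\infty^p$. The claim follows.

For $g\in L^p$ and $\epsilon>0$, consider the open set of $f\in C^\infty(M)$ such that $\int|L^qf-g|^pd\mu<\epsilon$ for some $q$. It is dense: given $f_0$, apply the claim to $g-L^qf_0$ with $q$ large. Apply Baire's theorem with countably many $g$, $\epsilon$ and $p\uparrow1$. For a residual set of $f$, the sequence $(L^qf)_q$ is then dense in every $L^p$ with $p<1$.

Finally,
$$\int\phi^{(q)}(s)\,f\circ\Phi_{-s}\,ds=\int\phi(s)\,(L^qf)\circ\Phi_{-s}\,ds.$$
The right side tends uniformly to $L^qf$ as the probability density $\phi\in C_c^\infty(0,\tau)$ concentrates at $0$. ∎

## 4. Zero entropy: proof of Theorem 3

We replace a string of independent blocks by one in which the blocks occur in equal pairs at random positions. This nearly halves the entropy. We show that it barely changes the expected distance, in a smoothed $\ell^1$ sense, to any fixed subspace. We then repeat the operation at infinitely many scales.

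Define $\psi$ by $\psi(0)=\psi'(0)=0$ and $\psi''(t)=(1+|t|)^{-5/4}$. It is even, convex and $4$-Lipschitz, and $\psi(1)\ge1/5$. For a subspace $W\subset\mathbb R^n$ put
$$F_W(x)=\min_{w\in W}\sum_j\psi(x_j-w_j).$$
This function is $4$-Lipschitz for the $\ell^1$ norm and vanishes on $W$.

### 4.1. Most pairs of blocks do not interact

**Lemma 6.** *There is an absolute constant $K_0$ with the following property. Let $K\ge K_0$ and $m\ge\exp(K^{9/10})$. Let $v_1,\dots,v_m\in\mathbb R^n$ have disjoint supports and Euclidean norms at most $\sqrt K$. For any $W$ and $x$, put*
$$\Delta_{bc}=F_W(x+v_b+v_c)-F_W(x+v_b)-F_W(x+v_c)+F_W(x).$$
*Then the average of $|\Delta_{bc}|$ over ordered pairs $b\ne c$ is at most $1$.*

It is essential that the exponent $9/10$ is less than $1$. This makes the entropy of a random pairing negligible compared with the length of the blocks.

*Proof.* Throughout, $K$ is large.

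**Step 1: recentring.** Let $\zeta=x-w$ be the optimal residual for $F_W(x)$. The vector $(\psi'(\zeta_j))_j$ is orthogonal to $W$. Set
$$\varphi_j(t)=\psi(\zeta_j+t)-\psi(\zeta_j)-\psi'(\zeta_j)t,\qquad
G(v)=\min_{u\in v+W}\sum_j\varphi_j(u_j).$$
Then $F_W(x+v)-G(v)$ is an affine function of $v$, and $G(0)=0$. Hence
$$\Delta_{bc}=G(v_b+v_c)-G(v_b)-G(v_c).$$

**Step 2: reduction to a well-conditioned problem.** Put
$$R=(13K)^{4/3},\quad Q=(4R)^{5/8}=O(K^{5/6}),\quad R_j=\max(R,|\zeta_j|/2),\quad a_j=(4R_j)^{-5/4}.$$
On $[-R_j,R_j]$ we have $\varphi_j''\ge a_j$. Therefore
$$\varphi_j(\pm R_j)\ge a_jR_j^2/2\ge R^{3/4}/12>K.$$
On the same interval there are two cases.

- If $R_j=R$, then $\varphi_j''\le1=Q^2a_j$, and $\log\varphi_j''$ is $\frac54$-Lipschitz.
- If $R_j>R$, then $|\zeta_j+t|\ge R_j$. So $\varphi_j''\le4^{5/4}a_j\le Q^2a_j$, and $\log\varphi_j''$ is $\frac5{4R_j}$-Lipschitz.

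Modify $\varphi_j$ outside this interval so that it stays $C^2$ and its second derivative is constant on each outer ray. This does not change $G(v)$ when $|v|^2\le2K$. Indeed, in both versions $u=v$ costs at most $K$, while any $u$ with some $|u_j|\ge R_j$ costs more than $K$.

Now let $s_j=(Qa_j)^{-1/2}\ge1$. Replace $\varphi_j(t)$ by $\varphi_j(s_jt)$, and divide the $j$-th coordinate of $W$ and of every $v_b$ by $s_j$. In the first case $s_j=Q^{1/2}$, and in the second $s_j\le R_j$. Keeping the old notation, we have on the whole line
$$Q^{-1}\le\varphi_j''\le Q,\qquad\operatorname{Lip}(\varphi_j'')\le\tfrac54Q^{3/2}\le Q^2 .$$
The $\Delta_{bc}$ are unchanged. The $v_b$ still have disjoint supports and norms at most $\sqrt K$.

**Step 3: a fixed-point equation.** We use the Peaceman–Rachford iteration [16], whose rate depends on the square root of the condition number.

Let $P$ be the orthogonal projection onto $W^\perp$, and let $\mathcal O=I-2P$, an orthogonal map. Let $u$ be the minimizer defining $G(v)$, and put $y(v)=(\varphi_j'(u_j))_j$. Then $Pu=Pv$ and $Py=y$. By convexity of the $\varphi_j$, the vector $y(v)$ is a subgradient of $G$ at $v$.

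Put $z(v)=u+y(v)$. Define a coordinatewise map $C$ by $C_j=2(\mathrm{id}+\varphi_j')^{-1}-\mathrm{id}$. Then $C(z)=u-y$, and so
$$z=\mathcal OC(z)+2Pv,\qquad y=P(z-v). \tag{4}$$
We have $C_j(0)=0$, and $C_j'=(1-\varphi_j'')/(1+\varphi_j'')$ at corresponding points. Thus
$$|C_j'|\le1-1/Q,\qquad\operatorname{Lip}(C_j')\le2Q^2\le K^2.$$
In particular,
$$|C_j(t)-C_j'(0)t|\le K^2t^2,\qquad|C_j(t+t')-C_j(t)-C_j(t')|\le K^2|tt'|. \tag{5}$$

Define $z^0(v)=0$ and $z^{i+1}(v)=\mathcal OC(z^i(v))+2Pv$. For $|v|^2\le2K$, the iterates and the fixed point have norm at most $2Q|v|\le K^2$. With $i_*=\lceil5Q\log K\rceil$, contraction gives
$$|z^{i_*}(v)-z(v)|\le K^{-3}. \tag{6}$$

**Step 4: the iterates are nearly additive.** Let $Z_i$ be the matrix with rows $z^i(v_b)$, $1\le b\le m$, and let $\|Z_i\|$ be its operator norm.

Apply $C$ to each row and subtract the linear part given by the $C_j'(0)$. By (5), the remainder matrix has absolute row sums at most $K^6$ and absolute column sums at most $K^2\|Z_i\|^2$. By Schur's test, its norm is at most $K^4\|Z_i\|$. Since the $v_b$ are orthogonal,
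$$\|Z_{i+1}\|\le(1+K^4)\|Z_i\|+2\sqrt K .$$
Hence $\|Z_i\|\le K^{5i}$.

Fix $c$ and $s\in[0,1]$, and put $v'=sv_c$. Let
$$d_i=\Big(\sum_{b\ne c}|z^i(v_b+v')-z^i(v_b)-z^i(v')|^2\Big)^{1/2}.$$
Since $C$ is a contraction, the second inequality in (5) gives
$$d_{i+1}\le d_i+K^2\Big(\sum_jz^i_j(v')^2\sum_bz^i_j(v_b)^2\Big)^{1/2}\le d_i+K^4\|Z_i\| .$$
So $d_i\le K^{5i}$.

Now $K^{5i_*}=\exp(O(K^{5/6}\log^2K))$, while $m\ge\exp(K^{9/10})$. Therefore $d_{i_*}/\sqrt{m-1}\le K^{-3}$. Together with (4) and (6), this yields
$$\frac1{m-1}\sum_{b\ne c}|y(v_b+sv_c)-y(v_b)-y(sv_c)|\le4K^{-3}. \tag{7}$$

**Step 5: conclusion.** Since $y$ is a subgradient of the convex function $G$,
$$\Delta_{bc}=\int_0^1\langle y(v_b+sv_c)-y(sv_c),\,v_c\rangle\,ds .$$
By (7), this differs from $\langle y(v_b),v_c\rangle$ by at most $4K^{-5/2}$ on average. Orthogonality of the $v_c$ gives
$$\sum_c\langle y(v_b),v_c\rangle^2\le K|y(v_b)|^2\le4K^5.$$
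The average of $|\Delta_{bc}|$ is thus at most $4K^{-5/2}+2K^{5/2}/\sqrt{m-1}\le1$. ∎

### 4.2. The random words

Fix $d\ge1$ and the alphabet $\mathcal A=\{-1,1\}^d$. Words of length $N$ are vectors in $\mathbb R^{dN}$. Take an integer $\ell_0\ge\max(K_0,1000)$, and let $\nu_0$ be uniform on $\mathcal A^{\ell_0}$.

Given a law $\nu_n$ on words of length $\ell_n$, put
$$K_n=4d\ell_n,\qquad m_n=\lceil\exp(K_n^{9/10})\rceil,\qquad M_n=\ell_nm_n,\qquad\ell_{n+1}=2M_n\ell_n .$$
To sample $\nu_{n+1}$, take $2M_n$ consecutive slots of length $\ell_n$ and choose a uniform perfect matching of them. For each matched pair, draw an independent $\nu_n$-word and write it in both slots.

**Lemma 7.** *If $W\subset\mathbb R^{d\ell_n}$ has dimension at most $d\ell_n/12$, then $\mathbb E_{\nu_n}F_W\ge d\ell_n/100$.*

*Proof.* Put $N=\ell_n$ and $D=dN$.

First let $x$ be uniform on $\{-1,1\}^D$. Use the convention $\operatorname{sign}0=1$. The sign patterns of vectors in $W$ have VC dimension at most $\dim W$. By the Sauer–Shelah lemma there are at most $(12e)^{D/12}\le e^{0.3D}$ of them. The subgaussian maximal inequality bounds the expected largest inner product of $x$ with a pattern by $\sqrt{0.6}\,D<0.8D$.

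So the expected Hamming distance from $x$ to the set of patterns is at least $D/10$. Each wrong sign costs at least $\psi(1)$. Therefore
$$\mathbb E_{\rm unif}F_W\ge dN/50. \tag{8}$$

Next fix $j<n$. We transform a concatenation $x$ of independent $\nu_j$-words into a concatenation of independent $\nu_{j+1}$-words, treating one group of $2M_j$ slots at a time. Within a group, repeat the following step $M_j$ times. Choose a uniform ordered pair $(b,c)$ of distinct unpaired slots, draw a fresh word $a\sim\nu_j$, and write $a$ in both slots.

Before any step, the unpaired slots of the group are independent $\nu_j$-words, conditionally on the pairs already formed and on all other slots. Let $v_b$ be the change in $x$ caused by writing $a$ in slot $b$ alone. Then $x+v_b$ and $x+v_c$ each have the same law as $x$. So the step changes $\mathbb EF_W$ by exactly $\mathbb E\Delta_{bc}$.

Condition on $x$, $a$ and the pairs already formed. The vectors $v_b$ have disjoint supports and satisfy $|v_b|^2\le K_j$, and $(b,c)$ is still uniform. Lemma 6 gives $|\mathbb E\Delta_{bc}|\le1$ as long as at least $m_j$ slots are unpaired.

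There are at most $m_j/2$ remaining steps. Each changes $F_W$ by at most $16d\ell_j$, by the Lipschitz bound. One group therefore costs at most $M_j+8d\ell_jm_j\le9dM_j$.

The $N/\ell_{j+1}$ groups together cost at most $5dN/\ell_j$. The sum over $j<n$ is at most $10dN/\ell_0\le dN/100$. Subtracting this from (8) proves the lemma. ∎

### 4.3. The stationary system

Concatenate independent $\nu_n$-words along $\mathbb Z$, with a uniform random offset. For $j\le n$, record the position $\theta_j\in\mathbb Z/\ell_j\mathbb Z$ of the origin within its level-$j$ word. Take the remaining $\theta_j$ independent and uniform. This defines a measure on $\mathcal A^{\mathbb Z}\times\prod_j\mathbb Z/\ell_j\mathbb Z$, invariant under shifting the sequence and adding $1$ to each $\theta_j$. Take a weak limit point as $n\to\infty$.

Every slot of a $\nu_{j+1}$-word has law $\nu_j$. Hence the limit has the following property for every $n$: the offset $\theta_n$ is uniform, and given $\theta_n$, each level-$n$ word has law $\nu_n$. Let $X_d$ be the shift on $\mathcal A^{\mathbb Z}$ with the marginal measure.

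**$X_d$ is ergodic.** Let $f$ depend on finitely many symbols. Average its shifts over the positions of the level-$(n+1)$ word containing the origin. By Birkhoff's theorem in both time directions, these averages converge almost surely to the ergodic limit of $f$. Up to an error $O_f(1/\ell_n)$, each average is the mean of $M_n$ independent, uniformly bounded variables, one per matched pair. Its variance tends to zero, so the ergodic limit is constant.

**$X_d$ has zero entropy.** Let $\eta_n=H(\nu_n)/\ell_n$, where $H$ is Shannon entropy. A block of $N$ symbols has entropy at most $\log\ell_n+(N/\ell_n+2)H(\nu_n)$. So the entropy of $X_d$ is at most $\eta_n$. There are at most $(2M_n)^{M_n}$ matchings, which gives
$$\eta_{n+1}\le\frac{\eta_n}2+\frac{\log(2M_n)}{2\ell_n}=\frac{\eta_n}2+O_d(\ell_n^{-1/10}).$$
Thus $\eta_n\to0$.

**$X_d$ has $\operatorname{mult}_1\ge d/12$.** Let $g(x)=x_0\in\mathbb R^d$, and let $\hat g$ be the output of a model with $r<d/12$ inputs. For large $n$, the space $W=W_{\ell_n}$ in (1) has dimension at most $d\ell_n/12$. The first $\ell_n$ translates of the event $\{\theta_n=0\}$ partition the space. So Lemma 7 gives
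$$\frac{d\ell_n}{100}\le\mathbb E_{\nu_n}F_W
\le4\,\mathbb E\Big[\sum_{i<\ell_n}|g-\hat g|_{\ell^1}(T^ix)\ \Big|\ \theta_n=0\Big]
=4\ell_n\sum_{j=1}^d\|g_j-\hat g_j\|_1 .$$
Some coordinate therefore has $L^1$ error at least $1/400$.

Finally, take an ergodic joining of all the $X_d$. Almost every ergodic component of their product is one. It has zero entropy because it is generated by zero-entropy factors. Conditional expectation shows that its $L^1$ multiplicity is at least that of each $X_d$, and hence infinite. ∎

## 5. Dependence on $p$: proof of Theorem 4

Part (a) is related in spirit to the non-rigidity of the trigonometric system in $L^p$ for $p<2$ [11], which we do not use. The Baire arguments follow the pattern of the supercyclicity criterion in linear dynamics.

**(a)** Write $e(t)=e^{2\pi it}$, and let $E$ denote integration in $y$. We have
$$T^n(x,y)=(x+n\alpha,\ y+2nx+n^2\alpha).$$
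For $k\ne0$, the translates of a character $e(lx+ky)$ are orthonormal. So the spectrum on $\ker E$ is absolutely continuous. The functions $e(ky)$, $k\ge1$, generate orthogonal cyclic spaces with Lebesgue spectral measure, so $\operatorname{mult}_2(T)=\infty$.

Fix $1\le p<2$. The next lemma gives filters that nearly annihilate a function of $\ker E$ in $L^p$ while staying bounded below on the spectrum.

**Lemma 8.** *For every trigonometric polynomial $f$ and $\epsilon>0$, there is a real Laurent polynomial $H$ with $|H|\ge1/2$ on the unit circle and $\|H(U)f-Ef\|_p<\epsilon$.*

*Proof.* Write $f=\sum_{|k|\le k_0}f_k$ with $f_k=e(ky)\phi_k(x)$. We use only that the $\phi_k$ are continuous. Fix an irrational $\beta$. For small real $t\neq0$, let
$$P(z)=\exp\big(t(z-z^{-1})\big)=\sum_jc_jz^j,\qquad P_k(\theta)=\sum_jc_j\,e(kj^2\beta)\,e(j\theta).$$
The $c_j$ are real and absolutely summable, $|P|=1$ on the circle, and $P(1)=1$. Parseval's identity gives $\|P_k\|_2=1$. Also
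$$|P_k(\theta)|^2=1-4t\sin(2\pi k\beta)\sin(2\pi\theta)+O(t^2).$$
Fix $t$ so small that $|P_k|$ is nonconstant for all $0<|k|\le k_0$. Since $p<2$, there is $\lambda<1$ with $\|P_k\|_p<\lambda$ for these $k$.

By Weyl's theorem there is a sequence $n\to\infty$ along which $n\alpha\to0$ and $n^2\alpha\to\beta$ modulo $1$. The formula for $T^{jn}$ and the summability of $(c_j)$ show that, along this sequence,
$$P(U^n)f_k-P_k(2knx)\,f_k\to0\quad\text{uniformly}.$$
For $k=0$ this says $P(U^n)f_0\to f_0$. For $k\ne0$, averaging the rapidly oscillating periodic factor gives
$$\|P(U^n)f_k\|_p\to\|P_k\|_p\|f_k\|_p .$$

So one filter $P(U^n)$ multiplies the norm of each $f_k$, $k\ne0$, by at most $\lambda$, and moves $f_0$ as little as we like. It preserves the form of the $f_k$, so we can repeat the step. A finite product $\prod_iP(z^{n_i})$ then sends $f$ to within $\epsilon/2$ of $f_0=Ef$. This product has modulus one and a real, absolutely convergent Laurent series. A long enough truncation is the required $H$. ∎

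Given a real trigonometric polynomial $g$ and $\epsilon>0$, consider the set of $f\in L^2$ for which some finite combination of past delays is within $3\epsilon$ of $g$ in $L^p$. This set is open. By Baire's theorem, with countably many $g$, $\epsilon$ and $p\uparrow2$, it suffices to prove that it is dense.

Start with a real trigonometric polynomial $f$ and $\eta>0$. After a small perturbation, every frequency of $Eg$ occurs in $Ef$. The eigenvalues $e(l\alpha)$ are distinct, so interpolation gives real polynomials $R_0$ and $R_1\ne0$ with
$$R_0(U)Ef=Eg,\qquad R_1(U)Ef=0.$$
Put $R=R_0+aR_1$ and $g'=g-Eg$. Let $\Omega$ be the subset of the circle where $|R|>2\|g'\|_2/\eta$. Make three choices in order.

1. As the real parameter $a\to\infty$, the complement of $\Omega$ has Lebesgue measure tending to zero. Fix $a$ with $\|g'-\mathbf 1_\Omega(U)g'\|_2<\epsilon$.
2. By Lemma 8, fix $H$ with $\|R(U)H(U)f-Eg\|_p<\epsilon$.
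3. Take $L$ large, with $L\alpha$ near $0$ modulo $1$, so that $c(z)=z^{-L}R(z)H(z)$ has no positive powers and $\|U^{-L}Eg-Eg\|_p<\epsilon$.

Define $w=(\mathbf 1_\Omega/c)(U)g'$ by the spectral theorem. It is real, because the multiplier takes conjugate values at conjugate points. Also $\|w\|_2\le\eta$. Finally,
$$c(U)(f+w)=U^{-L}R(U)H(U)f+\mathbf 1_\Omega(U)g'$$
is within $3\epsilon$ of $Eg+g'=g$ in $L^p$. This proves density. ∎

**(b)** Let $S$ be a Gaussian automorphism with simple continuous spectrum [17, Ch. 14], with spectral measure $\sigma$. Its Wiener chaoses $\mathcal H_n$ have spectral types $\sigma^{*n}$, and these are mutually singular.

Let $T=S\times S$, which is weakly mixing. Its $n$-th chaos is $\bigoplus_{i+j=n}\mathcal H_i\otimes\mathcal H_j$. This space has spectral type $\sigma^{*n}$ and multiplicity at least $n+1$.

We use two standard facts [18, Chs. 5–6]. For $p>1$, the projection onto each chaos is bounded from $L^p$ to $L^2$. A bounded element of a finite sum of chaoses is constant.

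The first fact gives $\operatorname{mult}_p(T)\ge n+1$ for every $n$ and every $p>1$. The second fact and the Hahn–Banach theorem show that, for each $n$, the constants and the chaoses of order greater than $n$ span a dense subspace of $L^1$.

Let $f$ have nonzero mean and lie in the chaoses of order at most $n$. As $n$ varies, such $f$ are dense in $L^2$. Approximate a given $g\in L^1$ by $c+g'$, where $c$ is constant and $g'$ lies in finitely many chaoses of order greater than $n$. By mutual singularity, for every $\eta>0$ the $L^2$ cyclic space of $f+\eta g'$ contains each of its chaos components. It therefore contains $c+g'$. Baire's theorem, as in (a), gives $\operatorname{mult}_1(T)=1$. ∎

## 6. What remains open

The proof of Theorem 3 uses convexity. It does not decide whether a zero-entropy map can have $\operatorname{mult}_p>1$ for some $p<1$. The positive results, Theorems 2(b) and 4, give no rates and no stability under noise.
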